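\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Desingularizing the Clifford tori]{Minimal surfaces in $\mathbb S^3$ desingularizing the Clifford tori without a divisibility condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all integers $k>m\geq2$ we construct a compact embedded minimal surface which desingularizes $m$ Clifford tori meeting at equal angles and has $k$ periods along a circle of intersection. Its genus is given by the continued fraction of $k/m$. The genus $1+2k(m-1)$ of Choe and Soret, who needed $2m\mid k$, is attained for every multiple $k\geq2m$ of $m$ and, by a second construction, for every large $k$. The first construction also desingularizes all of Lawson's ruled surfaces, and gives in every genus $g\geq5$ a surface with no orientation-reversing symmetry.
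\end{abstract}

\maketitle

A minimal surface in $\Sp$ is invariant under the half-turn about every great circle it contains. Lawson \cite{L} used this to assemble compact minimal surfaces from copies of one Plateau disk. His method works in low genus, but the circles must cut the surface into disks, and this restricts the possible symmetries.

Choe and Soret \cite{CS} applied it to $m$ Clifford tori which meet at equal angles along two polar great circles $C_1,C_2$. For each $k$ \emph{divisible by $2m$} they obtained embedded minimal surfaces of genus $1+2k(m-1)$ and area less than $2m\pi^2$, with $k$ periods along each circle and without reflection symmetry.

Kapouleas and Wiygul \cite{KW1} desingularized the same tori by gluing in Karcher's saddle towers. Their numbers of periods along $C_1$ and $C_2$ may differ, but both are \emph{large multiples of $m$}. In \cite{KW2} they identified some of these surfaces with those of \cite{CS}.

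Ketover used min-max methods to produce surfaces converging to these tori \cite{K1}, and surfaces of even genus converging to Lawson's Klein bottle $\tau_{1,2}$ \cite{K2}. Recently Bernstein and Ketover \cite{BK} desingularized halves of Lawson's Klein bottles by surfaces bounded by a great circle. They also discuss least area surfaces in lens spaces.

In this paper we remove the divisibility condition. We replace Lawson's disk by one of the essential spanning surfaces of a two-bridge link, which Hatcher and Thurston \cite{HT} indexed by continued fractions. Minimizing area in such a class gives an embedded minimal surface of the expected genus (Theorem 1). This desingularizes the $m$ tori for \emph{every} $k>m$, with the same area bound, and with genus $1+2k(m-1)$ whenever $m\mid k$ (Theorem 2). It also desingularizes all of Lawson's ruled surfaces (Theorem 3). If $m\nmid k$ the genus is different, but a gluing argument recovers the genus $1+2k(m-1)$ for all large $k$ (Theorem 4). Thus for each $m$ the conclusions of \cite[Theorem 1]{CS} hold for all but finitely many $k$. We do not know whether that exact genus is attained for the remaining $k$ with $m\nmid k$.

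The genera in \cite{CS} are all congruent to $1$ modulo $8$. Our surfaces include one without any orientation-reversing symmetry in each genus $g\geq5$.

\section{Helicoids and chains}

Write the points of $\Sp\subset\mathbb C^2$ as $(z,w)=(e^{i\alpha}\cos r,e^{i\beta}\sin r)$, $0\leq r\leq\pi/2$, and put $C_1=\{w=0\}$, $C_2=\{z=0\}$. Let $\T\subset SO(4)$ be the torus of translations of $(\alpha,\beta)$. Define the screw motion $\Phi^t$ and the half-turn $\iota$ by
$$\Phi^t(z,w)=(e^{it}z,e^{-it}w),\qquad \iota(z,w)=(\bar z,\bar w).$$
We identify $\chi=(a,b)\in\Z^2\setminus\{0\}$ with the angle $a\alpha+b\beta$. The \emph{helicoid} $H_\chi$ is the closure of $\{\sin\chi=0\}$. It is a ruled minimal surface, with $|b|$ sheets crossing along $C_1$ and $|a|$ along $C_2$, and
\begin{equation}\label{area}
\Area(H_\chi)=4\pi\int_0^{\pi/2}\sqrt{a^2\sin^2r+b^2\cos^2r}\,dr .
\end{equation}
For coprime $a,b\geq1$ it is Lawson's $\tau_{a,b}$. The union of the $m$ Clifford tori of \cite{CS} is congruent to $H_{(m,m)}$.

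A \emph{chain} is a sequence $\chi_0,\dots,\chi_e\in\Z^2$, $e\geq2$, such that $\chi_0=(N_1,0)$ and $\chi_e=(0,\pm N_2)$ with $N_1,N_2>0$, and
$$\chi_{j-1}+\chi_{j+1}=c_j\chi_j,\qquad c_j\in\Z,\quad |c_j|\geq2\qquad(0<j<e).$$
Any two consecutive vectors form a basis of the same lattice $L$, whose index we call $P$. The numbers $|\det(\chi_0,\chi_j)|$ increase strictly, so $p:=N_1N_2/P\geq2$.

Let $\Lambda\subset\T$ be the group of order $P$ preserving all $\chi\in L$, and let $G=\Lambda\cup\Lambda\iota$. The elements of $\Lambda\iota$ are half-turns. The union $\Gamma$ of their axes consists of the quarter circles $(\alpha,\beta)=\text{const}$ on which $\sin\chi=0$ for all $\chi\in L$. It meets $C_j$ in $2N_j$ points. The subgroup fixing $C_j$ pointwise has order $m_j=P/N_j$. Hence the set $\Theta$ of points with nontrivial stabilizer is the union of $\Gamma$ and of those $C_j$ with $m_j\geq2$. For such $j$ the points of $\Gamma\cap C_j$ are called \emph{vertices}.

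Choose disjoint closed intervals $I_1<\dots<I_e$ in $(0,\pi/2)$. Let $f_0,\dots,f_e$ be a smooth partition of unity, locally constant outside these intervals, such that $f_j=1-f_{j-1}$ increases from $0$ to $1$ on $I_j$, with positive derivative in the interior. Define
$$\Sigma_0=\Big\{\sum_{j=0}^e f_j(r)\sin\chi_j=0\Big\}.$$
This is a smooth connected $G$-invariant surface with $\Sigma_0\cap\Theta=\Gamma$. On it $r$ has $2N_1$ minima and $2N_2$ maxima. Its other critical points are the nondegenerate saddles where $f_{j-1}=f_j=1/2$ and $\sin\chi_{j-1}=-\sin\chi_j=\pm1$, and there are $2P$ of these for each $j$. So
\begin{equation}\label{genus}
\operatorname{genus}(\Sigma_0)=1+eP-N_1-N_2 .
\end{equation}

The quotient $O=\Sp/G$ is a topological 3-sphere. The tori $r=\text{const}$ project to spheres meeting $K=\Gamma/G$ in four points, and $K$ is a two-bridge link of determinant $p$. It bounds $S_0=\Sigma_0/G$, which has one saddle between each two consecutive slopes $\chi_{j-1},\chi_j$. Flattening the saddles into their level spheres exhibits $S_0$ as a plumbing of $e-1$ unknotted bands with $|c_1|,\dots,|c_{e-1}|$ half twists, as in \cite{HT}. These bands are $\pi_1$-essential because $|c_j|\geq2$, and a plumbing of $\pi_1$-essential surfaces, orientable or not, is $\pi_1$-essential \cite[Lemma 3.4]{O}. Therefore
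\begin{equation}\label{inj}
\pi_1(\operatorname{int}S_0)\longrightarrow\pi_1(O\setminus K)\quad\text{is injective.}
\end{equation}
Since $p\geq2$, the link $K$ is nontrivial and nonsplit. So its peripheral tori are $\pi_1$-injective in $O\setminus K$, and $(\Sp\setminus\Theta)/G$ is irreducible.

\section{Least area surfaces}

Can $\Sigma_0$ be made minimal? There is no evident mean convex domain having $\Gamma$ on its boundary, so a minimizing sequence might fold along $\Theta$ or lose topology there. We show that \eqref{inj} prevents both.

\begin{thm}
For every chain there exists a compact minimal surface $\Sigma\subset\Sp$ such that

{\rm(i)} $\Sigma$ is embedded and has genus $1+eP-N_1-N_2${\rm;}

{\rm(ii)} $\Sigma$ is invariant under $G$, and $\Sigma\cap\Theta=\Gamma${\rm;}

{\rm(iii)} $\Area(\Sigma)<\Area(H_{\chi_j})$ for every $j$ with $\chi_j\neq(\pm1,\pm1)$.
\end{thm}

Besides Allard's regularity theorem \cite{A} and Schoen's curvature estimate for stable surfaces \cite{S}, we use the following results.

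\smallskip
(HS) \emph{Let $F$ be a connected $\pi_1$-injective surface with nonempty boundary, properly embedded in a compact orientable irreducible Riemannian 3-manifold with strictly convex boundary. Then the isotopy class of $F$ rel boundary contains a smooth surface of least area.} See \cite[\S6]{HS}, and \cite{MSY} for closed surfaces.

(MY) \emph{Let $Y$ be a small ball of $\Sp$, or its intersection with finitely many hemispheres. A piecewise smooth Jordan curve in $\partial Y$, not lying in a flat face, bounds a least area disk in $Y$. Such disks are properly embedded, and two of them with disjoint boundaries are disjoint.} See \cite{MY1,MY2}.
\smallskip

The idea of separating a minimizing sequence into almost minimizing disks, used in Steps 2 and 3, comes from \cite{AS,MSY}.

\begin{proof}
\emph{Step 1: a minimizing sequence.}
Let $\mathcal C$ be the class of surfaces $G$-equivariantly isotopic to $\Sigma_0$, and let $\mathbf a$ be the infimum of their areas. Take a minimizing sequence $\Sigma_i$ and put $S_i=\Sigma_i/G$. Remove from $O$ a regular neighborhood of $\Theta/G$, of width less than $1/i$, which meets $S_i$ in a collar. In a thin neighborhood of the new boundary, change the metric by a factor between $1$ and $1+1/i$ so that this boundary becomes strictly convex. Apply (HS), put the collar back and round the corner.

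We may thus assume that, at distance more than $2/i$ from $\Theta$, the surface $\Sigma_i$ is minimal, and is stable in every ball disjoint from its other $G$-images. A subsequence converges to a $G$-invariant varifold $V$. It is stationary under invariant vector fields and so, by averaging, stationary. By \cite{S}, the convergence off $\Theta$ is smooth with multiplicity, and there the support of $V$ is an embedded minimal surface with $|A|\leq c/\operatorname{dist}(\cdot,\Theta)$. By monotonicity, the mass of $V$ within distance $\delta R$ of a geodesic arc of length $R$ is at most $c\delta R^2$. In particular $\Theta$ carries no mass and $V$ is integral.

\step{Step 2: disks are almost minimizing.}
Let $C$ be one of the great circles of $\Gamma\cup C_1\cup C_2$. Call a small ball $B=B(x,R)$, $x\in C$, \emph{admissible} if $B(x,2R)$ meets $\Theta$ only in $C$ and is disjoint from its images under the elements of $G$ not fixing $C$ pointwise. A \emph{slice} is a section of $B$ by a great sphere perpendicular to $C$. Let $Y$ be either $B$ or the part of $B$ between two slices. Radii and slices are always chosen so that $\partial Y$ is transverse to all $\Sigma_i$.

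If $C\subset\Gamma$, the component of $\Sigma_i\cap\partial Y$ through one point of $C\cap\partial Y$ is reversed by the half-turn about $C$. So it passes through the other point too. Taking $Y=B$ small, we see that $\Gamma\subset\operatorname{spt}V$.

Let $\gamma$ be a component of $\Sigma_i\cap\partial Y$ which misses $\Gamma$ and does not lie in a slice. Let $A(\gamma)$ be the least area of a disk in $\Sp$ spanning $\gamma$. We claim that $\gamma$ bounds a disk $\Delta\subset\Sigma_i\setminus\Theta$, and that
\begin{equation}\label{almost}
\Area(\Delta)\leq A(\gamma)+\Area(\Sigma_i)-\mathbf a .
\end{equation}
The image of $\gamma$ is a simple closed curve, contractible in $O\setminus K$. Indeed, if $C\not\subset\Gamma$ then $Y$ projects to a ball missing $K$, and if $C\subset\Gamma$ then $\gamma$ does not separate the two points of $C\cap\partial Y$. By \eqref{inj} the image bounds a disk in $\operatorname{int}S_i$, which lifts to $\Delta$.

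In polar coordinates about $x$, the map $\varrho\mapsto\min(\varrho,R,\pi-\varrho)$ is a 1-Lipschitz retraction of $\Sp$ onto $B$. Together with the convex hull property, this shows that $A(\gamma)$ is attained by a disk $D\subset Y$. The $G$-images of $\gamma$ are pairwise disjoint, so by (MY) those of $D$ are too. Hence $D$ misses $\Theta$ and embeds in $O$.

In $O$, let $F$ be $S_i$ minus the image of $\Delta$. Both $F$ and $D$ are transverse to $\partial Y$ along $\gamma$. So, after a perturbation changing the area arbitrarily little, their interiors meet in finitely many circles. Take a circle innermost on $D$, bounding $D'\subset D$. By \eqref{inj} it also bounds, as a curve of $F$, a disk $D''$ in the abstract surface $F\cup_\gamma D$. We have $\Area(D'')\geq\Area(D')$ because $D$ has least area. Replacing $D''$ by a nearby parallel copy of $D'$ reduces the number of circles. Repeating this, we reach an embedded surface which differs from $S_i$ only by the replacement of disks. By irreducibility it is isotopic to $S_i$, through an isotopy supported off $\Theta/G$. So its lift belongs to $\mathcal C$ after smoothing, and \eqref{almost} follows.

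\step{Step 3: no folding.}
Let $B(x_n,R_n)$ be admissible balls with $R_n\to0$. Suppose that $V$, magnified by $1/R_n$ about $x_n$, converges in the ball of radius $2$ to a nonzero sum $W$ of half-planes bounded by the axis, smoothly off the axis. We claim that $W$ is a plane with some multiplicity $q$, and that near the origin the magnified $V$ is, for large $n$, a sum of $q$ minimal graphs converging smoothly to this plane. It is enough to prove this along subsequences.

Let $\delta_n\to0$ slowly and let $i$ be large, depending on $n$. In $B(x_n,3R_n/2)$ and outside the tube of radius $\delta_nR_n$ about $C$, the surface $\Sigma_i$ consists of disjoint graphs over the half-planes. We call them \emph{leaves} and label them in cyclic order. In any slice at distance less than $R_n/2$ from $x_n$, the arcs of $\Sigma_i$ pair the leaves without crossing. So their number is even, say $2q$.

Consider two such slices, at fixed distinct heights after magnification, which induce the same pairing, independent of $i$ and $n$. Let $Y$ lie between them. Then $\Sigma_i\cap\partial Y$ contains $q$ curves, each running along one pair of leaves. At most one of them meets $\Gamma$. So $q-1$ of them bound disks $\Delta_1,\dots,\Delta_{q-1}$ satisfying \eqref{almost}.

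The retraction of Step 2 reduces areas by a definite factor in the shell $5R_n/4<\varrho<3R_n/2$. Hence the area of $\Delta_h$ in this shell tends to $0$ as $i\to\infty$. Every leaf reaches across the shell. It follows that $\Delta_h$ misses all the other leaves, and contains exactly those parts of its own two leaves which lie in $Y$. In particular the $\Delta_h$ are disjoint.

By \eqref{almost}, the varifold limit $V_h$ of $\Delta_h$ as $i\to\infty$ is stationary in $\operatorname{int}Y$. So is the remainder $V_q=V-V_1-\dots-V_{q-1}$. Each $V_h$ is integral, and outside the tube it is the limit of one pair of leaves. As $n\to\infty$ the magnified mass in the tube tends to zero, so the magnified $V_h$ converges to a stationary sum of two half-planes. Therefore \emph{paired leaves converge to opposite half-planes}. Since pairs do not cross, all these half-planes lie in one plane. Moreover the pairing is uniquely determined: it joins the $h$-th highest leaf on one side of the axis to the $h$-th highest on the other.

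There are only finitely many pairings. By the pigeonhole principle and passage to subsequences, we find two slices as above on each side of $x_n$. By uniqueness, the pairings found on the two sides agree. So we may repeat the argument with one slice on each side of $x_n$. Each $V_h$ then converges near the origin to the plane with multiplicity one, and Allard's theorem proves the claim.

\step{Step 4: regularity.}
Let $x\in\Theta\cap\operatorname{spt}V$ be a point other than a vertex, and let $C\subset\Theta$ be the circle through it. The link of a tangent cone at $x$ is an embedded geodesic away from the two poles. So it is either a union of half circles joining the poles, or a great circle missing them. In the second case some component of $\Sigma_i\cap\partial B(x,R)$ would link $C$, contrary to Step 2. Hence Step 3 applies, and near $x$ the varifold $V$ is a sum of $q$ minimal graphs. As the tangent cone is $q$ times a plane, they are all tangent at $x$. Two distinct ones would cross along at least four arcs issuing from $x$, whereas $\operatorname{spt}V$ is embedded off $C$. So they coincide, and $\operatorname{spt}V$ is smooth at $x$ and tangent to $C$.

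Now let $x$ be a vertex. The link of a tangent cone is a finite geodesic net, smooth and embedded off the axes. Near a point of an axis other than the origin, the cone is a sum of half-planes. By Step 3 it is a plane there, and the convergence to the cone is smooth. So the link is a great circle with multiplicity. Since this holds for every tangent cone, $\operatorname{spt}V$ is, in a punctured ball about $x$, a finite disjoint union of minimal annuli of density one at $x$. Each extends smoothly across $x$ by Allard's theorem, and by the maximum principle there is only one.

Thus $\Sigma=\operatorname{spt}V$ is a smooth embedded minimal surface. It is connected, as any two compact minimal surfaces in $\Sp$ intersect. So $V=q\Sigma$ for an integer $q$.

Suppose that $m_j\geq2$ and that $\Sigma$ meets $C_j$ at a point which is not a vertex. There $\Sigma$ is tangent to $C_j$, so by symmetry $m_j=2$ and $\Sigma$ contains an arc of $C_j$. By analyticity $C_j\subset\Sigma$. But at a vertex the circles of $\Gamma$ force $\Sigma$ to be perpendicular to $C_j$. This proves (ii).

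\step{Step 5: multiplicity and genus.}
Let $S=\Sigma/G$, and let $U$ be a tubular neighborhood of $K$ meeting $S$ in a collar. For large $i$, the part of $S_i$ outside $\operatorname{int}U$ consists of a $q$-sheeted graph $Z_i$ over $S\setminus\operatorname{int}U$, and possibly of pieces in thin tubes about $(\Theta/G)\setminus U$. On each component of $\partial U$, the boundary of $Z_i$ consists of $q$ parallel longitudes. These are nontrivial in $\pi_1(O\setminus K)$.

Let $F$ be a component of the closure of $S_i\setminus Z_i$. We claim that $F$ is an annulus. A circle of $S_i\cap\partial U$ inside a thin tube bounds a disk in $S_i$ by \eqref{inj}. This disk contains no longitude, so it misses $Z_i$. Apart from such disks, $F$ lies in one component of $U$. Hence $\pi_1(F)$ maps into a peripheral subgroup $\Z^2$. It does so injectively, by \eqref{inj} and because $\partial F$ is essential. So $F$ is an annulus or a M\"obius band. The latter is impossible, since a longitude is primitive in $\Z^2$.

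Suppose $q\geq2$. By Step 3, the highest sheets of $\Sigma_i$ on the two sides of a circle of $\Gamma$ are joined near that circle. The half-turn about it exchanges the two sides and reverses the order of the sheets. So on each component of $\partial U$ the first and the last longitude bound the same annulus $F$. These annuli, together with the image in $Z_i$ of the highest and lowest sheets, form a closed component of $S_i$. This is absurd, because $S_i$ is connected and has boundary.

So $q=1$, and $S_i$ is $Z_i$ with collars attached. Hence $S$ is homeomorphic to $S_0$. Both $\Sigma\setminus\Gamma\to\operatorname{int}S$ and $\Sigma_0\setminus\Gamma\to\operatorname{int}S_0$ are coverings of degree $2P$. Thus $\Sigma$ and $\Sigma_0$ have the same Euler characteristic, and (i) follows from \eqref{genus}.

\step{Step 6: area.}
We have $\Area(\Sigma)=\mathbf a$. Contract $I_1,\dots,I_j$ linearly towards $r=0$ and the other intervals towards $r=\pi/2$. This gives surfaces in $\mathcal C$ which agree with $H_{\chi_j}$ outside the $\delta$-neighborhood of $C_1\cup C_2$ and have area $O(\delta)$ inside it. So $\mathbf a\leq\Area(H_{\chi_j})$. If equality held, they would form a minimizing sequence converging smoothly off $C_1\cup C_2$, which is all that Steps 2 and 3 use. Then no two sheets of $H_{\chi_j}$ could cross along $C_1$ or $C_2$. Only $\chi_0$ and $\chi_e$ lie on the coordinate axes, and $N_1,N_2\geq p\geq2$. Hence $\chi_j=(\pm1,\pm1)$.
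\end{proof}

\section{Clifford tori and Lawson's surfaces}

We now choose a chain through a given helicoid. Let $a\geq1$, $b\geq2$ and $k>a$. Put $d=\gcd(a,k)$ and expand
$$\frac ka=c_1-\cfrac1{c_2-\cdots-\cfrac1{c_s}},\qquad c_j\geq2 .$$
Define $\chi_0=(k,0)$, $\chi_1=(a,b)$ and $\chi_{j+1}=c_j\chi_j-\chi_{j-1}$. The first coordinates are multiples of $d$ which decrease strictly to $d$ and then to $0$. So this is a chain with $e=s+1$, $P=kb$, $m_1=b$, $N_2=kb/d$ and $p=k/d$. Theorem 1 gives a surface $\Sigma(a,b,k)$ of genus
\begin{equation}\label{gab}
g=1+kb\Big(s+1-\frac1b-\frac1d\Big).
\end{equation}

\begin{thm}
Let $k>m\geq2$, let $d=\gcd(m,k)$, and let $s$ be the length of the above expansion of $k/m$. The compact minimal surface $T_{m,k}=\Sigma(m,m,k)$ has the following properties{\rm:}

{\rm(i)} it is embedded, meets $C_1$ in exactly $2k$ points, and has genus $1+k(m(s+1)-1-m/d)$, which is $1+2k(m-1)$ if $m\mid k${\rm;}

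{\rm(ii)} it is invariant under $\Phi^{2\pi/k}$ and under the rotation by $2\pi/m$ about $C_1${\rm;}

{\rm(iii)} it has no orientation-reversing symmetry if $k-m$ does not divide $m$ and $(m,k)\neq(2,5)${\rm;}

{\rm(iv)} $\Area(T_{m,k})<2m\pi^2${\rm;}

{\rm(v)} as $k\to\infty$ it converges to the $m$ Clifford tori $H_{(m,m)}$, as a varifold and smoothly off $C_1\cup C_2$.
\end{thm}

For instance, $T_{2,k}$ has genus $2k+1$ for even $k$ and $3k+1$ for odd $k$. The divisibility hypothesis in (iii) holds whenever $k>2m$.

\begin{thm}
For all $a\geq1$ and $b\geq2$, the embedded minimal surfaces $\Sigma(a,b,k)$ converge to $H_{(a,b)}$ in the same sense as $k\to\infty$. For every $g\geq5$, the surface $\Sigma(1,2,g-1)$ has genus $g$, area less than $\sqrt{10}\,\pi^2$, and no orientation-reversing symmetry.
\end{thm}

\begin{proof}[Proof of Theorems 2 and 3]
The assertions on genus, invariance, area and intersection with $C_1$ follow from Theorem 1, \eqref{gab} and \eqref{area}.

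The set $\Gamma$ consists of the rulings of $H_{(a,b)}$ with $k\alpha\in\pi\Z$, and these become dense as $k\to\infty$. By monotonicity, any varifold limit of $\Sigma(a,b,k)$ has density at least one everywhere on $H_{(a,b)}$. Its mass is at most $\Area(H_{(a,b)})$. So it is $H_{(a,b)}$ with multiplicity one, and Allard's theorem gives the smooth convergence.

It remains to exclude an orientation-reversing symmetry $f$ of $\Sigma=\Sigma(a,b,k)$, either for $(a,b)=(m,m)$ under the hypotheses of (iii), or for $(a,b)=(1,2)$ and $k\geq4$. Let $\mathcal G$ be the finite group of elements of $SO(4)$ preserving $\Sigma$ and each of its sides. It is normalized by $f$. It contains $\Lambda$, whose elements are products of two half-turns about circles in $\Sigma$.

Let $\Lambda'\subset\mathcal G$ lie in a conjugate of $\T$, and suppose that the subgroups fixing its two axes pointwise have orders $n_1,n_2\geq2$. Then $\Sigma$ can only meet these axes perpendicularly, and it does so in alternating directions. So $\Sigma/\Lambda'$ has an even number $2u_j$ of cone points from the $j$-th axis. If $g'$ is its genus, the Riemann--Hurwitz formula gives
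\begin{equation}\label{RH}
\frac{g-1}{|\Lambda'|}=g'-1+u_1\Big(1-\frac1{n_1}\Big)+u_2\Big(1-\frac1{n_2}\Big).
\end{equation}
If $g'=0$, then $\Lambda'$ is generated by the stabilizers of points, so $|\Lambda'|=n_1n_2$.

\step{Case 1: $f$ normalizes $\T$.}
Take $\Lambda'=\mathcal G\cap\T$, and let $L'\subset L$ be its lattice of invariant vectors. The set $\Sigma\cap C_1$ consists of $2k$ equally spaced points with alternating directions, so $(k,0)\in L'$. Hence $L'$ is generated by $(k,0)$ and $(ja,jb)$ for some $j\geq1$.

The lattice $L'$ is invariant under $(x,y)\mapsto(x,-y)$ or under $(x,y)\mapsto(y,-x)$. For $(a,b)=(1,2)$ the second is impossible, as $(0,k)\notin L$. In all other cases $(ja,-jb)\in L'$, and so $k\mid2ja$. Now $|\Lambda'|=jkb$, $n_1=jb$, $u_1=1$, $u_2\geq1$, and $n_2=\gcd(k,ja)$ is $k$ or $k/2$. If $n_2=k$, then $j\geq p$. If $n_2=k/2$, then $j\geq p/2$ and $g'\geq1$. Either way, \eqref{gab} and \eqref{RH} give
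$$s+1-\frac1d=j\Big(g'+u_2\Big(1-\frac1{n_2}\Big)\Big)\geq p\Big(1-\frac1k\Big)=p-\frac1d .$$
So the $s+2$ first coordinates of the chain exhaust the $p+1$ multiples of $d$ in $[0,k]$. Then $k-a=d$ divides $a$, a contradiction.

\step{Case 2: $f$ does not normalize $\T$.}
Under $SO(4)\to SO(3)\times SO(3)$, the translation by $(\alpha,\beta)$ goes to a pair of rotations by $\alpha+\beta$ and $\alpha-\beta$ about fixed axes. Conjugation by $f$ exchanges the factors, and hence the two images $\mathcal G_+,\mathcal G_-$ of $\mathcal G$. If one image contains an element of order at least $6$, both are cyclic or dihedral. Each then has a main axis, common to all its elements of order at least $3$. If these are the axes of $\T$, we are in Case 1.

For $(1,2)$, the images of $\Lambda$ have orders $2k\geq8$ and $2k/\gcd(3,k)\geq4$, so Case 1 applies. For $(m,m)$, put $k'=k/\gcd(2,k)$. The images have orders $m$ and $\operatorname{lcm}(k',m)$, and the latter is at least $2m$ because $k>m$ and $k\neq2m$. So Case 1 applies if $m\geq3$.

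Finally let $m=2$ and $k\geq6$. The motion $\Phi^{2\pi/k}$ and its conjugate by $f$ are quaternion multiplications from opposite sides. They generate a group $\Lambda'$ as above, with $|\Lambda'|=kk'$ and $n_1=n_2=k'$. So \eqref{RH} reads
$$\frac{g-1}k=k'(g'-1)+(k'-1)(u_1+u_2),$$
with $g'\geq1$ if $k$ is even. The left side is $3$ for odd $k$ and $2$ for even $k$. The only solution is $k=6$, $g'=1$, $u_1+u_2=1$. But for $k=6$ the group $\mathcal G_-$ has an element of order $6$. As we are not in Case 1, the image in $\mathcal G_+$ of the half-turn about $C_1$ reverses the main axis. This half-turn therefore exchanges the two axes of $\Lambda'$, and $u_1=u_2$, a contradiction.
\end{proof}

\section{Saddle towers}

Suppose we want a saddle tower with exactly $k$ periods along \emph{both} circles. If $m\nmid k$, the rotation by $2\pi/m$ about one circle does not preserve the tower on the other. So symmetry no longer fixes the angles between the wings, as it does in \cite{KW1}. Following Kapouleas \cite{Kp}, we take these angles as unknowns. They turn out to be determined by the requirement that every wing point at the axis.

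\begin{thm}
For every $m\geq2$ there is $k_0$ such that, for every integer $k\geq k_0$, there exists a compact minimal surface $T'_{m,k}$ with the following properties{\rm:}

{\rm(i)} it is embedded, meets each of $C_1,C_2$ in exactly $2k$ points, and has genus $1+2k(m-1)${\rm;}

{\rm(ii)} it is invariant under $\Phi^{2\pi/k}${\rm;}

{\rm(iii)} it has no orientation-reversing symmetry{\rm;}

{\rm(iv)} $\Area(T'_{m,k})<2m\pi^2${\rm;}

{\rm(v)} as $k\to\infty$ it converges to $H_{(m,m)}$, as a varifold and smoothly off $C_1\cup C_2$.
\end{thm}

\begin{proof}
Let $(\rho,\theta,t)$ be cylindrical coordinates on $\mathbb R^3$. Karcher's tower $\mathcal K$ (\cite{Ka}, \cite[\S2]{KW1}) is an embedded minimal surface of period $2\pi$ in $t$. It contains the horizontal lines $\theta\in\pi\Z/m$, $t\in\pi\Z$, and meets the axis only on these lines. For $\rho\geq\rho_0$ it consists of $2m$ \emph{wings}. They are graphs over the half-planes $\theta=j\pi/m$ of functions which are $O(e^{-\rho})$ with all derivatives.

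Modulo its period, $\mathcal K$ is conformally the $\zeta$-sphere minus the points $\zeta_j=e^{ij\pi/m}$. Up to a rotation its Gauss map is $\zeta^\mu$, where $\mu=m-1$. Near $\zeta_j$ we have $\rho=-\log|\zeta-\zeta_j|+O(1)$. The map $\zeta\mapsto e^{i\pi/m}\zeta$ is induced by an isometry of $\mathbb R^3$ preserving $\rho$ and $\partial_\theta$. Let $\nu$ be the unit normal. The Jacobi field $u^*=\nu\cdot\partial_\theta$ equals $(-1)^j\rho+o(1)$ at $\zeta_j$.

\step{Step 1: Jacobi fields.}
We claim that a $2\pi$-periodic Jacobi field $u$ with $u=A_j\rho+o(1)$ at each end $\zeta_j$ is a linear combination of $u^*$ and $\nu\cdot\partial_t$.

The space of such fields is invariant under $\zeta\mapsto e^{i\pi/m}\zeta$. After complexifying we may assume that $u(e^{i\pi/m}\zeta)=e^{i\ell\pi/m}u(\zeta)$, with $0\leq\ell\leq m$. In the coordinates $\zeta=e^{\tau+i\phi}$, the function $u$ is bounded as $\tau\to\pm\infty$ and satisfies
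$$u_{\tau\tau}+u_{\phi\phi}+\frac{2\mu^2}{\cosh^2\mu\tau}\,u=-2\pi\sum_jA_j\delta_{\zeta_j}.$$
Its Fourier coefficients $u_n(\tau)$ vanish unless $n\equiv\ell\pmod{2m}$, and then $u_n'$ jumps by $-2mA_0$ at $\tau=0$. On each half-line $u_n$ is a multiple of the bounded solution
$$e^{-|n\tau|}\big(|n|+\mu\tanh\mu|\tau|\big),$$
which has value $|n|$ and right derivative $\mu^2-n^2$ at $0$.

If $A_0=0$, only $n=0,\pm\mu$ can occur, and $u$ is a component of $\nu$. As it vanishes at all the ends, it is a multiple of $\nu\cdot\partial_t$. If $\ell=m$, we reduce to this case by subtracting a multiple of $u^*$. If $\ell=\mu$, the jump condition for $n=\mu$ forces $A_0=0$.

So suppose $A_0=1$ and $\ell\leq m-2$. Then
$$u_n(0)=m\,h(|n|),\qquad h(x)=\frac{x}{x^2-\mu^2},$$
and the same formula holds for $u^*$ with $n\equiv m$. The difference $u-u^*$ tends to $0$ at $\zeta_0$, so it extends smoothly there. Hence its Fourier series on the circle $\tau=0$ converges to $0$ at $\phi=0$. Since $h$ tends to zero at infinity, this means that
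$$h(\ell)+\sum_{i\geq0}\Big[h(2mi+2m-\ell)+h(2mi+2m+\ell)-2h(2mi+m)\Big]=0 .$$
But $h(\ell)\leq0$, and every bracket is negative because $h$ decreases on $(\mu,\infty)$. This contradiction proves the claim.

\step{Step 2: approximate solutions.}
Multiply the metric of $\Sp$ by $k^2$, and map $\{\rho\leq k\pi/4\}$ onto $\{r\leq\pi/4\}$ by
$$(\rho,\theta,t)\longmapsto\Phi^{t/k}\big(\cos(\rho/k),\,e^{i\theta}\sin(\rho/k)\big).$$
The pulled-back metrics converge locally smoothly to the Euclidean one. Each half-plane $\theta=\text{const}$ is mapped locally isometrically into the flat minimal annulus $\alpha+\beta=\theta$.

Cut off the graphing functions of the wings between $r=\pi/16$ and $r=\pi/8$. Let $M$ be the union of the resulting image of $\mathcal K$ and its image under $\sigma(z,w)=(w,z)$. This is a smooth embedded surface, invariant under $\Phi^{2\pi/k}$, $\iota$ and $\sigma$. Its Euler characteristic is $2k(2-2m)$, so its genus is $1+2k(m-1)$. Extend $\rho$ to $M$ as $k\min(r,\pi/2-r)$. Each wing now runs from one tower to the other.

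Let $\eta(\rho)$ be a cutoff function, equal to $0$ for $\rho\leq\rho_0$ and to $1$ for $\rho\geq\rho_0+1$. Fix a smooth $\psi(r)$ with $\psi=1$ for $r\leq\pi/8$ and $\psi(r)+\psi(\pi/2-r)=1$. Given small $\omega=(\omega_j)_{j\in\Z/2m}$ with $\omega_{-j}=-\omega_j$, move the $j$-th wing by
$$(z,w)\longmapsto\big(e^{i\omega_j\eta(1-\psi)}z,\ e^{i\omega_j\eta\psi}w\big).$$
This gives an embedded surface $M_\omega$ with the same symmetries. Its fundamental forms depend smoothly on $\omega$, uniformly in $k$. Its mean curvature differs from that of $M$ only where $\eta'\neq0$. Indeed, elsewhere the map is either rigid or takes part of a flat annulus into another such annulus.

We consider only functions $v$ on $M$ for which $v\nu$ is invariant under the three symmetries. Let $\mathcal Y$ be the space of such functions of class $C^{0,1/2}$, normed by the supremum of $e^{\rho/2}$ times the local H\"older norm. Let $\mathcal X$ be the space of pairs $(\omega,v)$, where $v\in C^{2,1/2}$ is weighted in the same way and has mean zero on the middle circle $r=\pi/4$ of every wing.

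Let $\mathcal H(\omega,v)\in\mathcal Y$ be the mean curvature of the normal graph of $v$ over $M_\omega$. On a fixed small ball of $\mathcal X$, the second derivative of $\mathcal H$ is bounded independently of $k$. The function $\mathcal H(0,0)$ is $O(e^{-\rho})$ uniformly in $k$, and tends to zero smoothly where $\rho$ is bounded. So $\|\mathcal H(0,0)\|\to0$.

\step{Step 3: the linearized equation.}
We have $D\mathcal H(0,0)(\omega,v)=Jv+\sum\omega_jw_j$, where $J$ is the Jacobi operator of $M$. The function $w_j$ is supported where $\eta'\neq0$ on the $j$-th wing, and it converges there to $J_{\mathcal K}(\eta u^*)$. This operator has index zero, since there are $m-1$ parameters $\omega_j$ and $m-1$ independent conditions on the means. We claim that its inverse exists and is bounded uniformly for large $k$.

First, there are $\rho_1$ and $c$, independent of $k$, such that
\begin{equation}\label{est}
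\|v\|\leq c\Big(\|Jv\|+\sup_{\rho\leq\rho_1}|v|\Big).
\end{equation}
To see this, use the coordinates $x=kr$ and $t$ on a wing. There $J$ differs from $J_0=\partial_x^2+\partial_t^2+4k^{-2}$ by an operator with coefficients $O(e^{-\rho})$. The mean $\bar v(x)$ of $v$ over $t$ vanishes at the middle $x=k\pi/4$, and so does $\bar v'$ because of $\sigma$. Integrating from the middle gives $|\bar v|\leq4e^{-\rho/2}\|J_0v\|$. The $L^2$ norm $y(x)$ of $v-\bar v$ over a period satisfies, weakly,
$$y''\geq(1-4k^{-2})\,y-c\,e^{-\rho/2}\|J_0v\|.$$
Comparing with a multiple of $\cosh\frac12(x-k\pi/4)$, we bound $e^{\rho/2}y$ in terms of $\|J_0v\|$ and its values at the two ends. Apply these bounds on the part of the wing where $\rho$ exceeds a large constant, so that $J-J_0$ can be absorbed. Schauder estimates then give \eqref{est}.

If the claim failed, there would be unit vectors $(\omega,v)\in\mathcal X$, with $k\to\infty$, whose images tend to zero. By \eqref{est}, a subsequence converges on $\mathcal K$ to a nonzero pair $(\omega,v)$ with $v=O(e^{-\rho/2})$. Adding $\omega_j\eta u^*$ to $v$ on the $j$-th wing, we get a Jacobi field $u$ as in Step 1. The field $u\nu$ is invariant under $(\theta,t)\mapsto(-\theta,-t)$, which reverses both $\partial_\theta$ and $\partial_t$. Hence $u=0$. Then $\omega=0$ and $v=0$, a contradiction.

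\step{Step 4: conclusion.}
By the inverse function theorem, $\mathcal H(\omega,v)=0$ has a solution for all large $k$, with $\|(\omega,v)\|\to0$. Let $T'_{m,k}$ be the corresponding surface. It is embedded because $M_\omega$ has a tubular neighborhood of uniform width, and (i), (ii) and (v) follow.

If (iii) failed for infinitely many $k$, then by (v) the union $H_{(m,m)}$ would have an orientation-reversing symmetry. But its symmetries preserve $C_1\cup C_2$ and the foliation $\alpha+\beta=\text{const}$. So they lie in the group generated by $\T$, $\iota$ and $\sigma$, which is contained in $SO(4)$.

For (iv), apply the divergence theorem to $\rho\partial_\rho$ on one period $\mathcal K_0$ of $\mathcal K$. As $R\to\infty$ this gives
$$\Area(\mathcal K_0\cap\{\rho\leq R\})=4\pi mR-\kappa+o(1),\qquad\kappa=\int_{\mathcal K_0}(\nu\cdot\partial_t)^2>0 .$$
The wings and $v$ decay exponentially, and $\omega$ changes the area of a period by $O(|\omega|)$. So, in the magnified metric, one period of $T'_{m,k}$ has area $2m\pi^2k-2\kappa+o(1)$. In the round metric we obtain
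$$\Area(T'_{m,k})=2m\pi^2-\frac{2\kappa+o(1)}k<2m\pi^2 .\qedhere$$
\end{proof}

\end{document}
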